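\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}\allowdisplaybreaks

\begin{document}

\title{\large\bf Breakdown of Classical Solutions to the Navier-Stokes Equation\\ in Super-Critical Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the Cauchy problem for the real, unforced Navier-Stokes equation (NS) in $\mathbb{R}^d$ with smooth data of finite energy. For every $d\geq 5$ we construct a $C^\infty$ datum, arbitrarily small in $H^{(d-5)/2}$, whose Leray-Hopf solution is unique and smooth for $t>0$, but is unbounded near every point of a straight line as $t\to0$. Thus no classical solution obeying the energy inequ... 
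\end{abstract}

\section{Introduction}

We consider the Cauchy problem for the incompressible Navier-Stokes equation (NS) in $\mathbb{R}^d$ without external force:
\begin{align}
u_t-\Delta u+u\cdot\nabla u+\nabla p=0,\quad {\rm div}\,u=0,\quad u(0,x)=u_0. \label{NS}
\end{align}
The velocity $u$ and the pressure $p$ are real valued. The dilation $u\mapsto \lambda u(\lambda^2t,\lambda x)$ preserves NS, together with the norms of the critical spaces $\dot H^{d/2-1}$, $L^d$ and $BMO^{-1}$, in which small data yield global smooth solutions (cf. \cite{Ka,KoTa}). The spaces $H^s$ with $s<d/2-1$ are super-critical. For $d\geq3$ they include the energy space $L^2$.

Feichtinger, Gr\"ochenig, Li and Wang \cite{FGLW} proved global existence and uniqueness, in every dimension, for data in the super-critical modulation spaces $E^s_{2,1}\supset L^2$ $(s<0)$ with spectrum in one octant. Nakanishi and Wang \cite{NaWa} extended this to a half space and to general equations. The spectral condition excludes real flows. For real flows, super-critical norms can inflate (cf. \cite{Luo,ChXi}). This leaves a more basic question: does a smooth real datum in a super-critical space generate a smooth solution?

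Recall that every divergence free $u_0\in L^2$ generates a Leray-Hopf solution \cite{Le,Ho}. This is a weak solution $u\in C_w([0,T];L^2)\cap L^2(0,T;H^1)$ with
\begin{align}
\|u(t)\|_2^2+2\int_0^t\|\nabla u(\tau)\|_2^2\,d\tau\leq\|u_0\|_2^2. \label{energy}
\end{align}
The regularity problem in the energy space asks whether the following statement holds.
\begin{itemize}
\item[(R)] Every divergence free $u_0\in C^\infty(\mathbb{R}^d)\cap L^2(\mathbb{R}^d)$ has a global solution which is smooth for $t>0$, continuous up to $t=0$, and satisfies \eqref{energy}.
\end{itemize}
For $d=3$ this is, up to the precise notion of a classical solution, Conjecture 1.14 of Tao \cite{Tao}. He proved that it is equivalent to the same conjecture for smooth $H^1$ data and to global well-posedness in $H^1$. He also found smooth $H^1$ data for which the pressure is not $C^2$ in time at $t=0$; in that example the velocity and its spatial derivatives remain continuous.

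In three dimensions, smoothness of the datum in a ball persists there for a short time for suitable weak solutions, whatever the datum is elsewhere; see Jia and \v{S}ver\'ak \cite{JiSv}. This rests on the local energy theory of Caffarelli, Kohn and Nirenberg \cite{CKN}, which Dong and Gu \cite{DoGu} and Wu \cite{Wu} developed for $d=4$. For $d\geq5$ the energy no longer controls its own flux. On the negative side, Li and Sinai \cite{LiSi} obtained blowup for complex solutions. Blowup with a smooth external force was announced by OpenAI \cite{OA}; see also Lei and Ren \cite{LeRe}.

We show that (R) is false in every dimension $d\geq5$.

\begin{thm}\label{thm1}
Let $d\geq5$ and $\varepsilon>0$. There exists a real divergence free $u_0\in C^\infty(\mathbb{R}^d)$ with $\|u_0\|_{H^{(d-5)/2}}\leq\varepsilon$ and the following properties.
\begin{itemize}
\item[\rm (i)] On every interval $[0,T]$, \eqref{NS} has exactly one Leray-Hopf solution $u$. It belongs to $C([0,\infty);L^2)\cap C((0,\infty);H^\infty)$ and satisfies \eqref{energy} with equality.
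\item[\rm (ii)] For every open ball $B$ meeting the $x_d$-axis,
\begin{align}
\limsup_{t\to0+}\|u(t)\|_{L^{d/2}(B)}=\infty. \label{blow}
\end{align}
\end{itemize}
In particular, for no $T>0$ does \eqref{NS} have a solution which satisfies \eqref{energy} and is locally bounded on $[0,T]\times\mathbb{R}^d$.
\end{thm}

Hence the analogue of (R) for smooth $H^m$ data fails if $d\geq2m+5$. The datum is also arbitrarily small in $E^s_{2,1}$ for any given $s<0$. The effect does not depend on the behavior of the datum at infinity, as the next result shows.

\begin{thm}\label{thm2}
Let $d\geq5$ and $\varepsilon>0$. There exists a real divergence free $u_0$ with $\|u_0\|_{H^{(d-5)/2}}\leq\varepsilon$, smooth in $\mathbb{R}^d\setminus\{0\}$ and harmonic in $\{|x|>\varepsilon\}$, such that {\rm (i)} holds and \eqref{blow} holds for every open ball meeting the positive $x_d$-axis.
\end{thm}

So local-in-space smoothing near the initial time fails for $d\geq5$: a singularity of the datum at one point spreads at once over a half line. We stress that the singularities in both theorems lie at $t=0$. The regularity problem for Schwartz data is not decided here in any dimension, and neither is (R) for $d=3,4$.

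The mechanism is as follows. A vortex ring of diameter $\ell$ and speed $U$ should live for a time $\ell^2$ and cover a distance $U\ell^2$, while its $\dot H^s$ norm is $U\ell^{d/2-s}$. If $s<d/2-2$, a ring of negligible norm can therefore travel arbitrarily far in an arbitrarily short time. For integer $s\geq0$ this is exactly the range $d\geq2s+5$. We send infinitely many such rings along one axis. The idea resembles the dispersive blowup of Bona and Saut \cite{BoSa}, and distant pieces are summed in a similar spirit in \cite{Tao,BoLi}.

The main work is to follow a ring of Reynolds number $Re$ over more than $Re^{2/3}$ diameters. For $d=3$, Gallay and \v{S}ver\'ak \cite{GaSv} followed a viscous ring for a power of $Re$ by asymptotic expansions. We use instead the Kelvin-Benjamin variational principle \cite{Be,FrTu}; see \cite{BCM,GJZ} for concentration arguments based on the energy of Euler flows. A new difficulty in higher dimensions is that the relative vorticity has no maximum principle near the axis. We control the wake of the ring essentially only in $L^1$, and prove that it does not return to the core. This uses the symmetrization of Delort \cite{De}, moment estimates in the manner of Marchioro \cite{Ma}, and moving weights like those of Martel and Merle \cite{MaMe}.

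We fix some notation. We put $k=d-2$, $\sigma=(d-5)/2$, $\langle x\rangle=(1+|x|^2)^{1/2}$, $a\wedge b=\min(a,b)$ and $H^\infty=\bigcap_mH^m$. The Leray projection is $\mathbb{P}$. Positive constants $c,C$, and those hidden in $\lesssim$, $\sim$ and $O(\cdot)$, depend only on $d$ unless a subscript says otherwise.

Section 2 collects facts on axisymmetric flows. Section 3 treats the variational problem, and Section 4 follows a single ring. We rescale it in Section 5 and prove Theorems \ref{thm1} and \ref{thm2} in Section 6. The Appendix verifies that the flows used in the construction are globally smooth.

\section{Preliminary on axisymmetric flows without swirl}

In Sections 2--4 the viscosity is a parameter $\nu>0$. Write $x=(y,z)\in\mathbb{R}^{d-1}\times\mathbb{R}$ and $r=|y|$. A vector field commuting with $O(d-1)$ has the form $u^ry/r+u^ze_d$. We identify it with the field $(u^r,u^z)$ on $\Pi=\{X=(r,z):r>0\}$. In these sections $\nabla$ and ${\rm div}$ are planar operators, and unmarked integrals are taken over $\Pi$ with respect to $dX=dr\,dz$. The vorticity $\omega=\partial_zu^r-\partial_ru^z$ satisfies
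\begin{align}
\partial_t\omega+{\rm div}(u\omega)=\nu L\omega,\qquad {\rm div}(r^ku)=0,\qquad L\omega={\rm div}\big(r^{-k}\nabla(r^k\omega)\big). \label{vort}
\end{align}
The adjoint of $L$ is $L^*\varphi=r^k{\rm div}(r^{-k}\nabla\varphi)$, and $L^*r^{k+1}=0$.

The velocity generated by a vorticity $w$ is $u[w]=r^{-k}(-\partial_z\psi,\partial_r\psi)$, where $\psi=\psi[w]$ solves $L^*\psi=-r^kw$. Equivalently, $\psi/r^{k+1}$ is the Newton potential of $w/r$ in $\mathbb{R}^{d+1}\times\mathbb{R}$. It follows (cf. \cite{MiTs}) that $\psi[w](X)=\int G(X,X')w(X')dX'$, where
$$
G=(rr')^{k/2}F(\xi),\qquad \xi=\frac{|X-X'|^2}{rr'},\qquad
F(\xi)=\frac1{2\pi}\int_0^\pi\frac{\sin^{k+1}\theta\,d\theta}{(\xi+2-2\cos\theta)^{d/2}}.
$$
From the integral one reads off that $F(\xi)=\frac1{4\pi}\log\frac1\xi+O(1)$ for $\xi\leq1$, and
\begin{align}
F(\xi)\sim(1+\xi)^{-d/2}\log(2+1/\xi),\qquad|\xi F'(\xi)|\lesssim(1+\xi)^{-d/2}. \label{F}
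\end{align}
Put $R=(r^2+r'^2+(z-z')^2)^{1/2}$, $\rho=r\wedge r'$ and $G_0=(rr')^{k+1}R^{-k-2}$. Then $(rr')^{k/2}(1+\xi)^{-d/2}\sim G_0$, and
\begin{align}
G\sim G_0\log(2+1/\xi),\qquad G_0\leq\rho^{k+1}/R\leq\rho^k. \label{G}
\end{align}
Let $K=r^{-k}(-\partial_zG,\partial_rG)$ be the kernel of $w\mapsto u[w]$.

\begin{lem}\label{kernel}
We have
\begin{align}
|K|+\frac Rr|K^r|\lesssim\frac{r'^{k+1}}{R^{k+1}|X-X'|}. \label{K}
\end{align}
If $|X-X'|\gtrsim R$, then $|\nabla_XK|\lesssim r'^{k+1}R^{-k-3}$.
\end{lem}
{\bf Proof.} By \eqref{F}, $|\partial_zG|\lesssim G_0/|X-X'|$ and $|\partial_rG|\lesssim G_0/|X-X'|+G/r$. Since $\log(2+1/\xi)\lesssim R/|X-X'|$, we get \eqref{K}. As a field on $\mathbb{R}^d$, $K(\cdot,X')$ is harmonic off the sphere $\{|y|=r',\,z=z'\}$. The interior gradient estimate on a ball of radius $|X-X'|/2$ gives the second bound. $\hfill\Box$\\

We will often combine \eqref{K} with the elementary inequality
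\begin{align}
\int\frac{|w(X')|}{|X-X'|}dX'\lesssim\|w\|_{L^\infty(\Pi)}^{1/2}\|w\|_{L^1(\Pi)}^{1/2}. \label{rearr}
\end{align}

\begin{lem}\label{sym}
Let $w\geq0$ be bounded and rapidly decreasing. Let $V$ be a vector field such that $V$, $V^r/r$ and the difference quotients of $V$ are polynomially bounded on ${\rm supp}\,w$. Then
\begin{align*}
\Big|\int wV\cdot\nabla\psi[w]-\frac k2\int w\psi[w]\frac{V^r}r\Big|
\lesssim\iint G_0\Big(\frac{|V^r(X)|}r+\frac{|V(X)-V(X')|}{|X-X'|}\Big)w(X)w(X').
\end{align*}
\end{lem}
{\bf Proof.} Since $G$ is symmetric, the first integral is $\frac12\iint(\mathcal{D}G)\,w(X)w(X')$, where $\mathcal{D}=V(X)\cdot\nabla_X+V(X')\cdot\nabla_{X'}$. With $q=V^r(X)/r+V^r(X')/r'$,
$$
\mathcal{D}G=\frac k2\,qG+(rr')^{k/2}\xi F'(\xi)\Big(2\frac{(V(X)-V(X'))\cdot(X-X')}{|X-X'|^2}-q\Big).
$$
Now apply \eqref{F}. $\hfill\Box$\\

For a function $\varphi$ we write
$$
V_\varphi=r^{-k}(\partial_z\varphi,-\partial_r\varphi),\qquad Q_\varphi(w)=\int w\,u[w]\cdot\nabla\varphi=\int wV_\varphi\cdot\nabla\psi[w].
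$$
The energy and the impulse are
$$
E(w)=\frac12\int w\psi[w]=\frac12\int r^k|u[w]|^2,\qquad I(w)=\int r^{k+1}w.
$$
If $w\in C_c^\infty(\Pi)$, then
\begin{align}
u[w]=\mathbb{P}(be_d)\in H^\infty,\qquad b(r,z)=\int_r^\infty w(r',z)dr'\in C_c^\infty(\mathbb{R}^d). \label{dens}
\end{align}
The next statement is proved in the Appendix.

\begin{prop}\label{global}
Let $0\leq w\in C_c^\infty(\Pi)$ and $\nu>0$. NS with viscosity $\nu$ and datum $u[w]$ has a solution $u=u[\omega]\in C([0,\infty);H^\infty)$. Its vorticity is nonnegative, is positive for $t>0$ if $w\neq0$, and has Gaussian decay on bounded time intervals. Moreover,
\begin{align}
\int\omega(t)\leq\int w,\qquad\nu\int_0^\infty\!\!\int r^k\omega^2\,dX\,dt\leq E(w). \label{apriori}
\end{align}
\end{prop}

\section{A variational property of thin vortex rings}

Let $\Sigma=\{1/4\leq r\leq2\}$ and $\lambda\gg1$. We denote
$$
\mathscr{A}=\Big\{w:\ 0\leq w\leq e^{2\lambda}r^k\chi_\Sigma,\ \int w\leq1\Big\},\qquad c_\lambda=\frac{k\lambda}{4\pi(k+1)},
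$$
$$
\mathscr{G}(w)=E(w)-c_\lambda I(w),\qquad\Psi[w]=\psi[w]-c_\lambda r^{k+1},\qquad S=\sup_{\mathscr{A}}\mathscr{G},
$$
where $\chi_\Sigma$ is the characteristic function of $\Sigma$. We need neither existence nor uniqueness of a maximizer. What matters is the factor $1/\lambda$ in the following estimate.

\begin{lem}\label{var}
Let $\lambda$ be sufficiently large. Then $S\sim\lambda$. If $w\in\mathscr{A}$ and $\mathscr{G}(w)\geq S-1$, then there is a disc $D$ of radius $1/100$, centered on the line $r=1$, such that $\mathscr{G}(w\chi_D)\geq\mathscr{G}(w)$ and
\begin{align}
1-\int_Dw\lesssim\frac{S-\mathscr{G}(w)}\lambda. \label{stab}
\end{align}
\end{lem}
{\bf Proof.} On $\Sigma\times\Sigma$ we have $G=\frac{r^k}{2\pi}\log^+\frac1{|X-X'|}+O(1)$. The uniform probability density on the disc of radius $e^{-\lambda}$ about $(1,0)$ belongs to $\mathscr{A}$. It shows that $S\geq\frac\lambda{4\pi(k+1)}-C$.

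Let $w\in\mathscr{A}$, and let $m(X)$ be the integral of $w$ over the disc of radius $1/300$ about $X$. Since $\log^+(1/t)\leq\lambda+\log^+(e^{-\lambda}/t)$ and $w\lesssim e^{2\lambda}$,
\begin{align}
\psi[w](X)\leq\frac{\lambda r^k}{2\pi}m(X)+C,\qquad X\in\Sigma. \label{psi}
\end{align}
Hence $\mathscr{G}(w)\leq\frac\lambda{4\pi}\int w\,(r^km-\frac k{k+1}r^{k+1})+C$, and $S\sim\lambda$. If $\mathscr{G}(w)\geq S-1$, these bounds give
$$
\frac{1-\int w}{k+1}+\int w\Big[\Big(\frac1{k+1}-r^k+\frac{kr^{k+1}}{k+1}\Big)+r^k(1-m)\Big]\lesssim\frac1\lambda.
$$
The polynomial in parentheses is nonnegative and vanishes only at $r=1$. So there is a point $X_*=(r_*,z_*)$ with $|r_*-1|\leq1/300$ and $m(X_*)\geq1-C/\lambda$. Let $D$ be centered at $(1,z_*)$. On $\Sigma\setminus D$ we have $m\lesssim1/\lambda$, and thus $\Psi[w]<0$ by \eqref{psi}. For $v=w\chi_D$ it follows that
$$
\mathscr{G}(w)-\mathscr{G}(v)=\int(w-v)\Psi[w]-E(w-v)\leq0.
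$$

Let $\kappa=1/\int v\in[1,2]$. The function $v_\kappa(r,z)=v(r,z/\kappa)$ belongs to $\mathscr{A}$, and $I(v_\kappa)=\kappa I(v)$. The stretching multiplies $\xi$ by a factor in $[1,\kappa^2]$, so \eqref{F} gives $E(v_\kappa)\geq\kappa^2E(v)-C(\kappa-1)$. Therefore
$$
S\geq\kappa^2\mathscr{G}(v)-C(\kappa-1)\geq\mathscr{G}(w)+(\kappa-1)\big(2\mathscr{G}(w)-C\big).
$$
Since $\mathscr{G}(w)\gtrsim\lambda$, this proves \eqref{stab}. $\hfill\Box$

\begin{cor}\label{data}
For small $h>0$ there exists $w_h\in\mathscr{A}\cap C_c^\infty(\Pi)$, supported within distance $1/50$ of $(1,0)$, such that $S-\mathscr{G}(w_h)\lesssim_\lambda h$ and $\|u[w_h]\|_{H^\sigma}\lesssim_\lambda h^{-\sigma}$.
\end{cor}
{\bf Proof.} By Lemma \ref{var} there is $w\in\mathscr{A}$, supported within distance $1/100$ of $(1,0)$, with $S-\mathscr{G}(w)\leq h$. Let $w_h$ be $(1+2h)^{-k}$ times a mollification of $w$ at scale $h$. Then $w_h\in\mathscr{A}$ and
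$$
\mathscr{G}(w_h)-\mathscr{G}(w)=\int(w_h-w)\Psi[(w_h+w)/2].
$$
The last factor is bounded and Lipschitz on $\Sigma$ with constants depending only on $\lambda$ and $d$. This gives the first bound. The second follows from \eqref{dens}. $\hfill\Box$

\section{Estimates for a viscous vortex ring}

For $0<\mu\ll1$ we put
$$
\nu=\mu^d,\qquad T=\mu^{1-d}|\log\mu|^{-d},\qquad h=\mu/|\log\mu|.
$$
Then, as $\mu\to0$,
\begin{align}
\nu T=o(\mu),\qquad T(\mu|\log\mu|)^{k+1}=o(1),\qquad(\nu T^2)^2\geq T. \label{param}
\end{align}
The function $\widetilde w$ below will represent the rings constructed earlier.

\begin{prop}\label{flight}
There exists $\lambda=\lambda(d)$ such that the following holds for every $A\geq1$ and $\mu<\mu_0(A)$. Let $\widetilde w\in C_c^\infty(\Pi)$ satisfy
$$
0\leq\widetilde w\leq A\nu T^{-2},\qquad{\rm supp}\,\widetilde w\subset\{T/A\leq r\leq AT,\ |z|\leq AT\}.
$$
Let $\omega$ be the solution in Proposition \ref{global} with $\omega(0)=w_h+\widetilde w$. Then there is a smooth function $a$ with $|a(0)|\leq1$ such that, for $0\leq t\leq T$,
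$$
a'(t)\geq1,\qquad\int_{|X-(1,a(t))|<1/10}\omega(t,X)\,dX\geq\frac12.
$$
\end{prop}

The proof fills this section. We choose $\lambda$ large and then $\mu$ small. The constants $c,C$ are independent of $\lambda$ and $A$, while $C_*$ and $o(\cdot)$ may depend on both.

\subsection{The core and the wake}

Fix $\beta\in C_c^\infty(1/2,3/2)$ with $0\leq\beta\leq1$ and $\beta=1$ on $[3/4,5/4]$. Let $a(t)$ be the unique root of
\begin{align}
\int\omega(t)\,\beta(r)\arctan(z-a(t))=0. \label{center}
\end{align}
It is smooth by the implicit function theorem, and $|a(0)|\leq1/50$. We use the moving coordinate $\zeta=z-a(t)$ and the discs $D_\delta=\{(r-1)^2+\zeta^2<\delta^2\}$. Fix a smooth convex domain $\Omega$ in the $(r,\zeta)$-plane with
$$
[1/2,3/2]\times[-3,3]\subset\Omega\subset[1/4,2]\times[-4,4].
$$

Let $\omega_1$ solve the linear equation $\partial_t\omega_1+{\rm div}(u\omega_1)=\nu L\omega_1$ in the moving domain $\Omega$, with zero boundary values and $\omega_1(0)=w_h$. Here $u=u[\omega]$ is the full velocity. We extend $\omega_1$ by zero and call $\omega_2=\omega-\omega_1$ the wake. On $\Omega$ we have $Lr^k=2k(k-1)r^{k-2}\leq32k^2r^k$. So the comparison principle gives
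$$
0\leq\omega_1\leq\omega,\qquad\omega_1\leq e^{2\lambda+32k^2\nu t}r^k.
$$
Let $\gamma_t\geq0$ be the measure on $\partial\Omega$ with density $\nu|\nabla\omega_1|$, and let $|\gamma_t|$ be its mass. For $i=1,2$,
\begin{align}
\frac d{dt}\int\omega_i\varphi=\int\omega_i\big(\partial_t\varphi+u\cdot\nabla\varphi+\nu L^*\varphi\big)+(-1)^i\int\varphi\,d\gamma_t. \label{weak}
\end{align}
All our test functions grow at most polynomially and vanish to order $k+1$ on the axis. If $\varphi=\varphi(r,\zeta)$, then $\partial_t\varphi=-a'\partial_\zeta\varphi$.

Since $\int\omega_1$ decreases, $e^{-32k^2\nu t}\omega_1\in\mathscr{A}$. We define the deficit
\begin{align}
\mathfrak{d}(t)=S-\mathscr{G}\big(e^{-32k^2\nu t}\omega_1(t)\big)=S-\mathscr{G}(\omega_1(t))+o(\mu),\qquad t\leq T. \label{deficit}
\end{align}
By Corollary \ref{data}, $\mathfrak{d}(0)=o(\mu)$. To measure the wake we put
$$
\phi=r^{k+1}g(r)\chi(\zeta),\qquad g=(1+\nu r^2)^{-2d},\qquad\chi=\zeta+\langle\zeta\rangle,\qquad J(t)=\int\omega_2\,\partial_\zeta\phi.
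$$
The functions $\chi$ and $\chi'$ are positive and increasing, and
\begin{align}
\chi=\langle\zeta\rangle\chi',\qquad\langle\zeta\rangle^{-2}\lesssim\chi'\leq2,\qquad\chi''\lesssim\chi'. \label{chi}
\end{align}
We have $g\sim1$ for $r\leq\nu^{-1/2}$, and $r^{-2}\leq\nu$ otherwise. Hence
\begin{align}
\frac{r^{k+1}}{(1+r+\zeta_-)^{k+3}}\lesssim\partial_\zeta\phi+\nu,\qquad\zeta_-=\max(-\zeta,0). \label{weight}
\end{align}

Let $T_*\in(0,T]$ be the largest time such that
\begin{align}
\mathfrak{d}(t)\leq\mu,\qquad\int_0^tJ\,d\tau\leq\mu\qquad(0\leq t\leq T_*). \label{boot}
\end{align}
We work on $[0,T_*]$ and improve both inequalities.

\subsection{Position and speed of the core}

By Lemma \ref{var}, $\omega_1$ has mass at least $1-C\mu/\lambda$ in a disc of radius $1/100$ centered at some point $(1,z_*)$. By \eqref{apriori}, $\int\omega\leq1+C_*\nu$. So \eqref{center} forces $|z_*-a|\leq1/50$, and this disc lies in $D_{1/10}$. Let $\omega_c$ be the restriction of $\omega_1$ to $D_{1/10}$, and $\omega_o=\omega_1-\omega_c$. Then
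\begin{align}
\int\omega_c\geq1-\mu,\qquad\int(\omega_o+\omega_2)\leq\mu,\qquad\int_0^t|\gamma_\tau|\,d\tau\leq1-\int\omega_1(t)\lesssim\frac\mu\lambda. \label{mass}
\end{align}
By \eqref{K} and \eqref{rearr}, $|u[\omega_1]|\leq C_*$ everywhere. For $\omega_o$ the right side of \eqref{rearr} is at most $C_*\sqrt\mu\leq1$. Therefore both $v=u[\omega_c]$ and $v=u[\omega_1]$ satisfy
\begin{align}
|v|+|v^r|/r\lesssim\langle\zeta\rangle^{-2}\qquad\mbox{outside }D_{1/5}. \label{slow}
\end{align}

Next we differentiate \eqref{center}. With $\varphi=\beta(r)\arctan\zeta$,
$$
a'\int\omega\,\partial_\zeta\varphi=Q_\varphi(\omega)+O(\nu),\qquad0<\int\omega\,\partial_\zeta\varphi\leq2.
$$
The field $V_\varphi$ is bounded, Lipschitz and supported in $\{1/2\leq r\leq3/2\}$. Moreover, $V_\varphi^r\geq0$, and $V_\varphi^r\gtrsim1$ on $D_{1/10}$. Lemma \ref{sym} and \eqref{G} give $Q_\varphi(\omega)\geq c\int\omega_c\psi[\omega_1]-C$. Since
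$$
\int\omega_c\psi[\omega_1]=2E(\omega_1)-o(1)\geq2S-o(1),
$$
we conclude that
\begin{align}
a'\geq c\lambda. \label{speed}
\end{align}
By \eqref{slow} and \eqref{speed}, the core moves much faster than the flow it induces outside $D_{1/5}$.

The kernel $G$ has a logarithmic singularity, which we cut off by setting
$$
\mathscr{R}(t)=\nu^{-1}\iint_{\xi<\nu^{4d}}r^{k-2}\log(1/\xi)\,\omega(X)\omega(X').
$$
On this set $r\sim r'$ and $|X-X'|\leq2\nu^{2d}r$. Using $\omega(X)\omega(X')\leq\omega(X)^2+\omega(X')^2$, we get $\mathscr{R}\lesssim\nu^{4d-2}\int r^k\omega^2$. Also $E(\omega(0))\leq C_*(1+\nu^2T^k)\leq\nu^{-d}$. So \eqref{apriori} implies that
\begin{align}
\int_0^T\mathscr{R}\,dt\leq\nu. \label{rem}
\end{align}
Now let $0\leq w\leq\omega$, $\int w\leq\mu$ and $0\leq\partial_\zeta\varphi\lesssim\nu^{-1}r^{k-1}$. By \eqref{G}, $GV_\varphi^r/r\lesssim r^{-1}\partial_\zeta\varphi\,\log(2+1/\xi)$. Splitting at $\xi=\nu^{4d}$ in Lemma \ref{sym}, we obtain
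\begin{align}
|Q_\varphi(w)|\lesssim\mu|\log\mu|\int w\frac{\partial_\zeta\varphi}r+\mathscr{R}+\iint G_0\frac{|V_\varphi(X)-V_\varphi(X')|}{|X-X'|}w(X)w(X'). \label{Q}
\end{align}

\subsection{The wake does not return to the core}

\begin{lem}\label{noreturn}
On $[0,T_*]$ we have $\int_{D_{1/4}}\omega_2\leq C_*\nu$.
\end{lem}
{\bf Proof.} {\it Step} 1. We introduce two weights. Let $j=8d+1$, and let $\Theta(t)$ be the multiple of $\int_{-\infty}^t((\tau-1)(2-\tau))_+^jd\tau$ with $\Theta(2)=1$. For $i=0,1$ put
$$
f_i=6\arctan r\cdot\arctan(\zeta-1+3i\beta(r)),\quad\phi_i=\Theta(f_i),\quad\alpha_i=((f_i-1)(2-f_i))_+.
$$
We have $\phi_i=0$ if $\zeta-1+3i\beta\leq0$. We have $\phi_i=1$ if $\zeta-1+3i\beta\geq1$ and $r\geq1/2$. Hence $\phi_1-\phi_0\geq0$ is supported in $[1/2,3/2]\times[-2,2]\subset\Omega$. On $D_{1/4}$, $\phi_0=0$ and $\phi_1=1$.

Where $\alpha_i>0$, we have $r\gtrsim1$ and $\zeta\geq-2$, and also $r\leq1/2$ if $\zeta\geq2$. The first and second derivatives of $f_i$ are bounded. Thus
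\begin{align}
|\nabla\phi_i|\lesssim\alpha_i^j,\qquad\partial_\zeta\phi_i\sim\langle\zeta\rangle^{-2}\alpha_i^j,\qquad|L^*\phi_i|\lesssim\alpha_i^{j-1},\qquad\alpha_i^{j+1}\lesssim\phi_i. \label{phii}
\end{align}
Considering the cases $\alpha_i\leq\mu^{1/4}$ and $\alpha_i>\mu^{1/4}$, we find
\begin{align}
\langle\zeta\rangle^{-2}\alpha_i^{j-1}\lesssim\mu^{-1/4}\partial_\zeta\phi_i+\nu^2,\qquad\alpha_i^{j-1}\lesssim\mu^{-1/2}\phi_i+\nu^2. \label{absorb}
\end{align}

{\it Step} 2. We claim that, if $0\leq w\leq\omega$ and $\int w\leq\mu$, then
\begin{align}
|Q_{\phi_i}(w)|+\nu\int w|L^*\phi_i|\lesssim\int w\,\partial_\zeta\phi_i+\frac{J+\nu}{\sqrt\mu}\int w\phi_i+\nu^2(1+J)+\mathscr{R}. \label{Qi}
\end{align}
Only the double integral in \eqref{Q} needs attention. By symmetry we may assume there that $\alpha_i(X)\geq\alpha_i(X')$ and $\alpha_i(X)>0$. Write $V_{\phi_i}=\alpha_i^jY$, where $|Y|+|\nabla Y|\lesssim\langle r\rangle^{-k}$ for $r\gtrsim1$. Since $\alpha_i$ is bounded and Lipschitz,
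\begin{align*}
|V_{\phi_i}(X)-V_{\phi_i}(X')|&\leq|\alpha_i^j(X)-\alpha_i^j(X')|\,|Y(X)|+\alpha_i^j(X')|Y(X)-Y(X')|\\
&\lesssim\alpha_i^{j-1}(X)\langle\rho\rangle^{-k}\big(1\wedge|X-X'|\big).
\end{align*}
By \eqref{G}, the kernel of the double integral is at most $C\alpha_i^{j-1}(X)\,\Xi$, where
$$
\Xi=\frac{\rho^{k+1}}{\langle\rho\rangle^kR\,\langle X-X'\rangle}\leq1.
$$
We check that
\begin{align}
\int\Xi\,w(X')\,dX'\lesssim\mu\langle\zeta\rangle^{-2}+J+\nu. \label{Xi}
\end{align}
This is clear if $\zeta\leq8$. If $\zeta>8$, then $r\sim1$ and $\Xi\lesssim(1\wedge r')^{k+1}\langle X-X'\rangle^{-2}$. For $\zeta'\leq4$ this is $O(\langle\zeta\rangle^{-2})$. For $\zeta'>4$ it is $O(\partial_\zeta\phi(X')+\nu)$ by \eqref{weight}, and there $w\leq\omega=\omega_2$. This proves \eqref{Xi}. Now \eqref{Qi} follows from \eqref{Q}, \eqref{phii} and \eqref{absorb}.

{\it Step} 3. Define
$$
N=2\int\omega\phi_0+\int\omega_2(\phi_1-\phi_0),\qquad Z=\int\omega\,\partial_\zeta\phi_0+\int\omega_2\,\partial_\zeta\phi_1.
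$$
Since $\omega_2\leq\omega$, we have $N\geq\int\omega\phi_0+\int\omega_2\phi_1$. Also $N(0)\leq2\int\widetilde w\leq C_*\nu$. We compute $N'$ from \eqref{weak}. The measure $\gamma_t$ does not contribute, because $\phi_1=\phi_0$ on $\partial\Omega$. The terms containing $a'$ sum to at most $-a'Z$. With $w=\omega_o+\omega_2$, the transport terms are
\begin{align*}
\int\omega\,u\cdot\nabla\phi_0&=\int w\,u[\omega_c]\cdot\nabla\phi_0+Q_{\phi_0}(w),\\
\int\omega_2\,u\cdot\nabla\phi_i&=\int\omega_2\,u[\omega_1]\cdot\nabla\phi_i+Q_{\phi_i}(\omega_2).
\end{align*}
The first term on each right side is $O(Z)$ by \eqref{slow} and \eqref{phii}. So \eqref{speed} and \eqref{Qi} give
$$
N'\leq(C-c\lambda)Z+C\mu^{-1/2}(J+\nu)N+C\nu^2(1+J)+C\mathscr{R}.
$$
For large $\lambda$ the first term is nonpositive. By \eqref{param} and \eqref{boot}, the time integral of $\mu^{-1/2}(J+\nu)$ is $o(1)$. Gronwall's inequality and \eqref{rem} yield $N\leq C_*\nu$. $\hfill\Box$

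\subsection{The wake is left behind}

\begin{lem}\label{behind}
We have $\lambda\int_0^{T_*}J\,dt\leq C\mu/\lambda+o(\mu)$.
\end{lem}
{\bf Proof.} Let $P=\int\omega_2\phi$. By \eqref{param}, $P(0)\leq C_*\nu T^d(\nu T^2)^{-2d}\leq C_*\nu$. Put $\widetilde g=(k+1)g+rg'$. Then
$$
V_\phi=(rg\chi',-\widetilde g\chi),\qquad|\widetilde g|+|(rg)'|\lesssim g,\qquad|\widetilde g'|\lesssim\nu rg.
$$
Suppose that $\zeta\geq\zeta'$. We vary first $\zeta$ and then $r$. Since $g$ decreases, \eqref{chi} gives
$$
\frac{|V_\phi(X)-V_\phi(X')|}{|X-X'|}\lesssim(1+r)g(r)\chi'(\zeta)+g(\rho)\chi'(\zeta')+\nu Rg(\rho)\chi(\zeta').
$$
By \eqref{G}, the product of this with $G_0$ is $O(H(X)+H(X'))$, where $H=(1+1/r)\partial_\zeta\phi+\nu\phi$. Put $\mu_1=\mu|\log\mu|$. Considering $r\geq\mu_1$ and $r<\mu_1$, we have $\mu_1\partial_\zeta\phi/r\leq\partial_\zeta\phi+2\mu_1^{k+1}$. So \eqref{Q} implies that
$$
|Q_\phi(\omega_2)|\lesssim J+\mu\mu_1^{k+1}+\nu P+\mathscr{R}.
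$$

Outside $D_{1/5}$ we have $|u[\omega_1]\cdot\nabla\phi|\lesssim\partial_\zeta\phi$, by \eqref{slow} and $r|\partial_r\phi|\lesssim\phi=\langle\zeta\rangle\partial_\zeta\phi$. Inside $D_{1/5}$ we use Lemma \ref{noreturn}. Thus
$$
\int\omega_2\,|u[\omega_1]\cdot\nabla\phi|\leq CJ+C_*\nu.
$$
Finally, $|L^*\phi|=|r^{k+1}g\chi''+r^k\widetilde g'\chi|\lesssim\phi$, and $\phi\lesssim1$ on $\partial\Omega$. From \eqref{weak} and \eqref{speed},
$$
P'+(c\lambda-C)J\leq C\nu P+C|\gamma_t|+C_*\nu+C\mu\mu_1^{k+1}+C\mathscr{R}.
$$
We multiply by $e^{-C\nu t}$, integrate, and apply \eqref{param}, \eqref{mass} and \eqref{rem}. $\hfill\Box$

\subsection{Energy of the core}

{\bf Proof of Proposition \ref{flight}.} Write $\Psi=\Psi[\omega_1]$. Since $L^*\Psi=-r^k\omega_1$, \eqref{weak} gives
\begin{align}
\frac d{dt}\mathscr{G}(\omega_1)=\int\omega_1u\cdot\nabla\Psi-\nu\int r^k\omega_1^2-\int\Psi\,d\gamma_t. \label{dG}
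\end{align}
The second term is bounded by $C_*\nu$. On $\partial\Omega$ we have $\psi[\omega_1]\lesssim1$ by \eqref{psi} and \eqref{mass}. So $\Psi<0$ there, and the last term is nonnegative.

Lemma \ref{sym} with $V=(0,1)$ gives $\int\omega_1\partial_z\Psi=0$. Since $u[\omega_1]\cdot\nabla\Psi=(k+1)c_\lambda\partial_z\Psi$, the velocity $u[\omega_1]$ does not contribute to \eqref{dG}. Therefore
$$
\int\omega_1u\cdot\nabla\Psi=\int\omega_2(X')W(X')\,dX',\qquad W(X')=\int\omega_1K(\cdot,X')\cdot\nabla\Psi.
$$
On $\Omega$ we have $|\nabla\Psi|\leq C_*$. Hence $|W|\leq C_*$ everywhere.

Now let $X'\notin D_{1/4}$ and $\varpi=r'^{k+1}(1+r'+|\zeta'|)^{-k-3}$. In the definition of $W$ we may replace $K(\cdot,X')$ by
$$
V=K(\cdot,X')-\big(0,K^z(X_0,X')\big),\qquad X_0=(1,a(t)).
$$
By Lemma \ref{kernel}, $|V|+|\nabla V|\lesssim\varpi$ on $D_{1/10}$, and $|V|\lesssim\varpi(1+|X-X'|^{-1})$ on $\Omega$. We decompose
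$$
W=\int\omega_cV\cdot\nabla\psi[\omega_c]-c_\lambda\int\omega_cV\cdot\nabla r^{k+1}+\int\omega_cV\cdot\nabla\psi[\omega_o]+\int\omega_oV\cdot\nabla\Psi.
$$
By Lemma \ref{sym} and \eqref{psi}, the first term is $O(\varpi E(\omega_c))=O(\lambda\varpi)$. The second is also $O(\lambda\varpi)$. The last two are at most $C_*\sqrt\mu\,\varpi$ in modulus, by \eqref{rearr} and \eqref{mass}. So \eqref{weight} gives $|W|\lesssim\lambda(\partial_\zeta\phi+\nu)$ outside $D_{1/4}$.

Together with Lemma \ref{noreturn}, this shows that
$$
\frac d{dt}\mathscr{G}(\omega_1)\geq-C\lambda J-C_*\nu.
$$
By \eqref{deficit} and Lemma \ref{behind}, $\mathfrak{d}(t)\leq C\mu/\lambda+o(\mu)$. For large $\lambda$ and small $\mu$, both inequalities in \eqref{boot} thus hold with $\mu/2$ in place of $\mu$. By continuity $T_*=T$. The conclusions are contained in \eqref{mass} and \eqref{speed}. $\hfill\Box$

\section{Scaling property of vortex rings}

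We return to viscosity one.

\begin{prop}\label{shot}
Let $0\leq w_*\in C_c^\infty(\Pi)$, $z_0\in\mathbb{R}$, $\ell\geq1$ and $\delta>0$. There exists $0\leq w\in C_c^\infty(\Pi)$, supported within distance $\delta$ of $(0,z_0)$, with $\|u[w]\|_{H^\sigma}\leq\delta$ and the following property. Let $v$ solve \eqref{NS} with datum $u[w_*+w]$. For each $z_*\in[z_0,z_0+\ell]$ there is $t\in(0,\delta)$ such that
$$
\|v(t)\|_{L^{d/2}(B(z_*e_d,\delta))}\geq1/\delta.
$$
\end{prop}
{\bf Proof.} We may assume that $z_0=0$. Let $M=T/\ell$ and $\widetilde w=\nu M^{-2}w_*(\cdot/M)$. The hypotheses of Proposition \ref{flight} hold with $A$ independent of $\mu$. Let $u$ be the corresponding solution with viscosity $\nu$. Then
$$
v(t,x)=\nu^{-1}M\,u(\nu^{-1}M^2t,Mx)
$$
solves \eqref{NS}. Its initial vorticity is $w_*+w$, where $w=\nu^{-1}M^2w_h(M\,\cdot)$ is supported in $\{|X|\leq2/M\}$. Since $1+\sigma-d/2=-3/2$, Corollary \ref{data} gives
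$$
\|u[w]\|_{H^\sigma}\lesssim\nu^{-1}M^{-3/2}h^{-\sigma}\lesssim_\ell\mu^{-d+\frac32(d-1)-\frac{d-5}2}|\log\mu|^C=\mu|\log\mu|^C.
$$

We have $|a(0)|\leq1$ and $a(T)\geq T-1$. So for $z_*\in[0,\ell]$ there is $\tau\in(0,T]$ with $|a(\tau)-Mz_*|\leq2$. Since $\omega\geq0$, the circulation of $u(\tau)$ has modulus at least $1/2$ on each circle in $\Pi$ with center $(1,a(\tau))$ and radius in $[1/10,1/2]$. Integrating over the radius and using H\"older's inequality, we get $\|u(\tau)\|_{L^{d/2}(B(Mz_*e_d,4))}\gtrsim1$. At the time $t=\nu\tau/M^2\leq\nu\ell^2/T$ this becomes
$$
\|v(t)\|_{L^{d/2}(B(z_*e_d,4/M))}\gtrsim\frac1{\nu M}=\frac\ell{\nu T}.
$$
It remains to take $\mu$ small. $\hfill\Box$

\section{Initial data in $H^{(d-5)/2}$}

If $U\in C([0,T];H^\infty)$ solves NS and $v$ is a Leray-Hopf solution, then
\begin{align}
\|v(t)-U(t)\|_2\leq\|v(0)-U(0)\|_2\exp\int_0^t\|\nabla U\|_\infty\,d\tau. \label{ws}
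\end{align}
This is the classical weak-strong estimate (cf. \cite{Le}). It uses only \eqref{energy} and the weak formulation tested with $U$, so it holds in every dimension. We also need that a small $L^2$ perturbation soon becomes small in $H^m$. We obtain this by iterating a splitting of the type used by Calder\'on \cite{Ca}.

\begin{lem}\label{smooth}
Let $m>d/2+1$ be an integer, $0<\tau<T$ and $\eta>0$. Let $U\in C([0,T];H^\infty)$ solve NS. There exists $\delta>0$ such that every solution $v\in C([0,T];H^\infty)$ with $\|v(0)-U(0)\|_2\leq\delta$ satisfies
$$
\sup_{[0,T]}\|v-U\|_2+\sup_{[\tau,T]}\|v-U\|_{H^m}\leq\eta.
$$
\end{lem}
{\bf Proof.} The first term is controlled by \eqref{ws}. By the $H^m$ energy estimate there is $b=b(U,m)$ such that any smooth solution $V$ with $\|V-U\|_{H^m}\leq1$ satisfies
\begin{align}
\frac d{dt}\|V-U\|_{H^m}\leq b\|V-U\|_{H^m},\qquad\|\nabla V\|_\infty\leq b. \label{Hm}
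\end{align}
Suppose that $V$ starts from $U(0)$ and solves NS except for jumps of total $H^m$ size $\eta'<e^{-bT}$. Then $V$ can be continued, and $\|V-U\|_{H^m}\leq e^{bT}\eta'$.

Put $\delta_i=2^{-i}\delta$, $N_i=\delta_i^{-1/(2m)}$ and $h_i=4N_i^{-2}$. We construct such a $V$ and times $0=t_0<t_1<\cdots$ with $\|v(t_i)-V(t_i+)\|_2\leq\delta_i$. Given $t_i$, continue $V$ as a solution. For small $\delta$, the energy identity for $v-V$ gives
$$
\|(v-V)(t)\|_2^2+2\int_{t_i}^t\|\nabla(v-V)\|_2^2\leq2\delta_i^2,\qquad t_i<t\leq t_i+h_i.
$$
Choose $t_{i+1}\in(t_i,t_i+h_i]$ at which $\|\nabla(v-V)\|_2^2\leq\delta_i^2/h_i$. At this time we add to $V$ the part of $v-V$ with frequencies at most $N_i$. The jump has $H^m$ norm $\lesssim_mN_i^m\delta_i=\delta_i^{1/2}$. The remaining difference has $L^2$ norm at most $\delta_i/(N_i\sqrt{h_i})=\delta_{i+1}$.

The jumps have total size $\lesssim_m\delta^{1/2}$, and $t_i\uparrow t_\infty\lesssim_m\delta^{1/m}$. So for small $\delta$ the construction never stops, and $t_\infty<\tau$. Since $V(t_i+)\to v(t_\infty)$ in $L^2$, we have $\|(v-U)(t_\infty)\|_{H^m}\lesssim_me^{bT}\delta^{1/2}$. Now apply \eqref{Hm} to $v$ on $[t_\infty,T]$. $\hfill\Box$\\

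\noindent{\bf Proof of Theorems \ref{thm1} and \ref{thm2}.} Assume that $\varepsilon<1$. For Theorem \ref{thm1} put $z_n=-n$ and $\ell_n=2n$. For Theorem \ref{thm2} put $z_n=0$ and $\ell_n=n$.

{\it Step} 1. We choose $0\leq w_n\in C_c^\infty(\Pi)$ and $\tau_n>0$ by induction. Let $u^n$ be the global solution with datum $u[w_1+\cdots+w_n]$, and
$$
\Lambda_n=\max_{i\leq n}\ \exp\int_0^i\|\nabla u^i\|_\infty\,dt.
$$
We start from $u^0=0$ and $\tau_0=1/2$. Given $u^{n-1}$ and $\tau_{n-1}$, choose $\delta_n\leq2^{-n}\varepsilon/\Lambda_{n-1}$ so small that Lemma \ref{smooth} applies with $U=u^{n-1}$, $m=d+n$, $\tau=\tau_{n-1}$, $T=n$ and $\eta=2^{-n}$. Let $w_n$ be given by Proposition \ref{shot} with $w_*=w_1+\cdots+w_{n-1}$ and parameters $z_n,\ell_n,\delta_n$. Then
\begin{align}
\sup_{[0,n]}\|u^n-u^{n-1}\|_2+\sup_{[\tau_{n-1},n]}\|u^n-u^{n-1}\|_{H^{d+n}}\leq2^{-n}. \label{cauchy}
\end{align}
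For each of the finitely many points $z_*\in[z_n,z_n+\ell_n]\cap n^{-1}\mathbb{Z}$, fix a time $t(n,z_*)\in(0,2^{-n})$ with
\begin{align}
\|u^n(t(n,z_*))\|_{L^{d/2}(B(z_*e_d,2^{-n}))}\geq2^n. \label{large}
\end{align}
Choose $\tau_n\in(0,\tau_{n-1})$ smaller than all these times.

{\it Step} 2. The series $u_0=\sum_nu[w_n]$ converges in $H^\sigma$, and $\|u_0\|_{H^\sigma}\leq\varepsilon$. The field $u[w_n]$ is smooth, and it is harmonic outside $B(z_ne_d,\delta_n)$. An $L^2$ limit of harmonic fields is harmonic. Hence $u_0$ is smooth in every ball that meets only finitely many of the balls $B(z_ne_d,\delta_n)$, and harmonic in every ball that meets none. This gives the asserted regularity of $u_0$ in both theorems.

By \eqref{cauchy}, $u^n$ converges to some $u\in C([0,\infty);L^2)\cap C((0,\infty);H^\infty)$. This limit solves \eqref{NS}. It satisfies the energy equality between positive times, and from $t=0$ by continuity.

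{\it Step} 3. Let $v$ be any Leray-Hopf solution on $[0,T]$ with datum $u_0$. For $n\geq T$, \eqref{ws} gives
$$
\sup_{[0,T]}\|v-u^n\|_2\leq\Lambda_n\sum_{i>n}\delta_i\leq2^{-n}.
$$
So $v=u$, which proves (i).

{\it Step} 4. Let $B$ be an open ball meeting the axis, or the positive half axis in the case of Theorem \ref{thm2}. For all large $n$ it contains one of the balls in \eqref{large}. At the corresponding time $t=t(n,z_*)\geq\tau_n$, \eqref{cauchy} gives $\|u(t)-u^n(t)\|_{H^d}\leq1$. Since $H^d\subset L^{d/2}$, we get $\|u(t)\|_{L^{d/2}(B)}\geq2^n-C$. This proves \eqref{blow}. $\hfill\Box$

\section{Appendix}

We prove Proposition \ref{global} by the rescaling argument of Koch, Nadirashvili, Seregin and \v{S}ver\'ak \cite{KNSS}.\\

\noindent{\bf Proof of Proposition \ref{global}.} We may assume that $\nu=1$. By \eqref{dens} there is a unique maximal solution $u\in C([0,T^*);H^\infty)$, and it commutes with $O(d-1)$. The function $\eta=\omega/r$, regarded as a function on $\mathbb{R}^{d+1}\times\mathbb{R}$ which is radial in the first variable, satisfies
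\begin{align}
\partial_t\eta+u^r\partial_r\eta+u^z\partial_z\eta-(k-1)\frac{u^r}r\eta=\Delta_{\mathbb{R}^{d+2}}\eta. \label{eta}
\end{align}
The coefficients are smooth and bounded on compact subintervals of $[0,T^*)$. The maximum principle gives the sign and the Gaussian decay of $\omega$. The field $u-u[\omega]$ is harmonic and tends to zero at infinity, so it vanishes. Integrating \eqref{vort} over $\Pi$, we get
\begin{align}
\int\omega(t)+(k+1)\int_0^t\!\!\int_{\mathbb{R}}\eta(\tau,0,z)\,dz\,d\tau=\Gamma:=\int w. \label{flux}
\end{align}
Together with the energy identity, this gives \eqref{apriori} up to time $T^*$.

Suppose that $T^*<\infty$. Then $u$ is unbounded, and there are $t_n\to T^*$ and $(r_n,z_n)$ such that
$$
M_n=|u(t_n,r_n,z_n)|=\sup_{t\leq t_n}\|u(t)\|_\infty\to\infty.
$$
The fields $u_n(t,x)=M_n^{-1}u(t_n+M_n^{-2}t,\,z_ne_d+M_n^{-1}x)$ are mild solutions bounded by $1$ on $[-M_n^2t_n,0]$. Hence each of their derivatives is bounded uniformly on $[1-M_n^2t_n,0]$ (cf. \cite{KNSS}). Both terms on the left of \eqref{flux} are invariant under this scaling. By \eqref{K}, for every planar disc $D$ of radius $\varrho$,
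\begin{align}
\int_{D\cap\Pi}|u_n(0,X)|\,dX\lesssim\Gamma\varrho. \label{morrey}
\end{align}
After passing to a subsequence, there are two cases.

Suppose first that $M_nr_n$ is bounded. Then $u_n$ converges locally smoothly to an axisymmetric solution $\bar u$, whose $\bar\eta\geq0$ solves \eqref{eta}. The double integral in \eqref{flux} is finite up to $T^*$, so its part over $[t_n-M_n^{-2},t_n]$ tends to zero. Thus $\bar\eta$ vanishes on the axis for $-1\leq t\leq0$. The strong maximum principle gives $\bar\eta(0)=0$.

Suppose next that $M_nr_n\to\infty$. We move $(M_nr_n,0)$ to the origin of the $(r,z)$-plane. The limit $\bar u$ is a bounded divergence free field on $(-\infty,0]\times\mathbb{R}^2$. Its vorticity is bounded and satisfies $\partial_t\bar\omega+\bar u\cdot\nabla\bar\omega=\Delta\bar\omega$ and $\|\bar\omega(t)\|_1\leq\Gamma$. Nash's inequality $\|f\|_2^2\lesssim\|f\|_1\|\nabla f\|_2$ and the $L^2$ identity give $\|\bar\omega(0)\|_2^2\lesssim\Gamma^2/|t|$ for every $t<0$. So $\bar\omega(0)=0$.

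In both cases $\bar u(0)$ is bounded, divergence free and curl free. Hence it is a constant vector, of length $1$. This contradicts \eqref{morrey} for large $\varrho$. Therefore $T^*=\infty$. $\hfill\Box$

\footnotesize
\begin{thebibliography}{99}

\bibitem{BCM} D. Benedetto, E. Caglioti and C. Marchioro, On the motion of a vortex ring with a sharply concentrated vorticity, Math. Methods Appl. Sci., {\bf 23} (2000), 147--168.

\bibitem{Be} T. B. Benjamin, The alliance of practical and analytical insights into the nonlinear problems of fluid mechanics, Lecture Notes in Math., {\bf 503} (1976), 8--29.

\bibitem{BoSa} J. L. Bona and J.-C. Saut, Dispersive blowup of solutions of generalized Korteweg-de Vries equations, J. Differential Equations, {\bf 103} (1993), 3--57.

\bibitem{BoLi} J. Bourgain and D. Li, Strong ill-posedness of the incompressible Euler equation in borderline Sobolev spaces, Invent. Math., {\bf 201} (2015), 97--157.

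\bibitem{CKN} L. Caffarelli, R. Kohn and L. Nirenberg, Partial regularity of suitable weak solutions of the Navier-Stokes equations, Comm. Pure Appl. Math., {\bf 35} (1982), 771--831.

\bibitem{Ca} C. P. Calder\'on, Existence of weak solutions for the Navier-Stokes equations with initial data in $L^p$, Trans. Amer. Math. Soc., {\bf 318} (1990), 179--200.

\bibitem{ChXi} Q. Chen and Y. Xie, Vortex ring expansion mechanism for strong ill-posedness of the Navier-Stokes equations, arXiv:2612.03927.

\bibitem{De} J.-M. Delort, Existence de nappes de tourbillon en dimension deux, J. Amer. Math. Soc., {\bf 4} (1991), 553--586.

\bibitem{DoGu} H. Dong and X. Gu, Partial regularity of solutions to the four-dimensional Navier-Stokes equations, Dyn. Partial Differ. Equ., {\bf 11} (2014), 53--69.

\bibitem{FGLW} H. G. Feichtinger, K. Gr\"ochenig, K. Li and B. Wang, Navier-Stokes equation in super-critical spaces $E^s_{p,q}$, Ann. Inst. H. Poincar\'e C, {\bf 38} (2021), 139--173.

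\bibitem{FrTu} A. Friedman and B. Turkington, Vortex rings: existence and asymptotic estimates, Trans. Amer. Math. Soc., {\bf 268} (1981), 1--37.

\bibitem{GaSv} T. Gallay and V. \v{S}ver\'ak, Vanishing viscosity limit for axisymmetric vortex rings, Invent. Math., {\bf 237} (2024), 275--348.

\bibitem{GJZ} D. Guo, I.-J. Jeong and L. Zhao, Global dynamics of a single vortex ring, arXiv:2602.20131.

\bibitem{Ho} E. Hopf, \"Uber die Anfangswertaufgabe f\"ur die hydrodynamischen Grundgleichungen, Math. Nachr., {\bf 4} (1951), 213--231.

\bibitem{JiSv} H. Jia and V. \v{S}ver\'ak, Local-in-space estimates near initial time for weak solutions of the Navier-Stokes equations and forward self-similar solutions, Invent. Math., {\bf 196} (2014), 233--265.

\bibitem{Ka} T. Kato, Strong $L^p$-solutions of the Navier-Stokes equation in $\mathbb{R}^m$, with applications to weak solutions, Math. Z., {\bf 187} (1984), 471--480.

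\bibitem{KNSS} G. Koch, N. Nadirashvili, G. Seregin and V. \v{S}ver\'ak, Liouville theorems for the Navier-Stokes equations and applications, Acta Math., {\bf 203} (2009), 83--105.

\bibitem{KoTa} H. Koch and D. Tataru, Well-posedness for the Navier-Stokes equations, Adv. Math., {\bf 157} (2001), 22--35.

\bibitem{LeRe} Z. Lei and X. Ren, A simplified proof of finite-time blowup of Navier-Stokes with smooth forcing, arXiv:2611.41379.

\bibitem{Le} J. Leray, Sur le mouvement d'un liquide visqueux emplissant l'espace, Acta Math., {\bf 63} (1934), 193--248.

\bibitem{LiSi} D. Li and Ya. G. Sinai, Blow ups of complex solutions of the 3D Navier-Stokes system and renormalization group method, J. Eur. Math. Soc., {\bf 10} (2008), 267--313.

\bibitem{Luo} X. Luo, Illposedness of incompressible fluids in supercritical Sobolev spaces, preprint, 2024.

\bibitem{Ma} C. Marchioro, Bounds on the growth of the support of a vortex patch, Comm. Math. Phys., {\bf 164} (1994), 507--524.

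\bibitem{MaMe} Y. Martel and F. Merle, Asymptotic stability of solitons for subcritical generalized KdV equations, Arch. Ration. Mech. Anal., {\bf 157} (2001), 219--254.

\bibitem{MiTs} E. Miller and T.-P. Tsai, On the regularity of axisymmetric, swirl-free solutions of the Euler equation in four and higher dimensions, arXiv:2204.13406.

\bibitem{NaWa} K. Nakanishi and B. Wang, Global wellposedness of general nonlinear evolution equations for distributions on the Fourier half space, arXiv:2401.09746.

\bibitem{OA} OpenAI, Finite time blowup for Navier-Stokes, manuscript, September 2026.

\bibitem{Tao} T. Tao, Localisation and compactness properties of the Navier-Stokes global regularity problem, Anal. PDE, {\bf 6} (2013), 25--107.

\bibitem{Wu} B. Wu, Partially regular weak solutions of the Navier-Stokes equations in $\mathbb{R}^4\times[0,\infty[$, arXiv:2008.05802.

\end{thebibliography}
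\end{document}
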